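# Pure Private Mean Estimation in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under pure $\epsilon$-differential privacy, about $\frac{d}{\alpha^2\epsilon}$ samples are necessary and sufficient to estimate the mean of a bounded-covariance distribution on $\mathbb R^d$ to error $\alpha$. [HKM22] attained this bound in polynomial time, by sampling from an exponential mechanism whose score is a sum-of-squares program. The known fast estimators need $d^{3/2}$ samples. We attain the optimal bound, up to logarithmic factors, in worst-case time $\widetilde O(nd+d^\omega)$, where $\omega$ is the matrix multiplication exponent. We also obtain near-optimal pure private estimators for the mean of an isotropic light-tailed distribution and for an unknown Gaussian. With high probability, these too run in matrix multiplication time. Our warm start uses the stability of SGD on the geometric median, discovered by [KLTY25]. Our boosting step subsamples the data and adds Gaussian noise, after *subtracting* the subsample's second moment from the noise covariance.

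## 1 Introduction

In the *mean estimation* problem, we receive i.i.d. samples $\mathcal D=\{x_i\}_{i\in[n]}\subset\mathbb R^d$ from a distribution satisfying

$$\mathbb E\,x=\mu,\qquad \|\mu\|\le R,\qquad \mathrm{Cov}(x)\preceq I, \tag{1}$$

and we seek $\hat\mu$ with $\|\hat\mu-\mu\|\le\alpha$. This is among the most basic tasks in statistics, and it is a subroutine for many others.

We study (1) subject to *pure* differential privacy (DP, Definition 1). Unlike approximate $(\epsilon,\delta)$-DP, the pure notion tolerates no failure event, however unlikely. It also protects groups of every size.

Under approximate DP, problem (1) has a simple solution [KSU20]. One locates the data coarsely, clips it to radius about $\sqrt d/\alpha$, and adds Gaussian noise to the average. This takes nearly-linear time and $\widetilde O(\frac d{\alpha^2\epsilon})$ samples. Under pure DP, noise calibrated to the clipping radius must be longer by a factor of about $\sqrt d$, so the same method needs $\frac{d^{3/2}}{\alpha^2\epsilon}$ samples. The loss is not statistical: exponential-time estimators match the packing lower bound of order $\frac d{\alpha^2\epsilon}+\frac{d\log R}\epsilon$, up to logarithmic factors [BD14, KSU20, HKM22].

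Hopkins, Kamath and Majid [HKM22] gave the first polynomial-time estimator that avoids this loss. Later, [HKMN23] obtained the sharper Gaussian rate $\frac d{\alpha^2}+\frac d{\alpha\epsilon}$ and handled unknown covariances. Both algorithms run a sampler over a convex domain and solve a sum-of-squares semidefinite program at each step, so their runtimes are large polynomials. To our knowledge, all polynomial-time pure private estimators with nearly-linear sample complexity in $d$ are of this kind. This leaves open whether optimal pure private estimation is possible at the cost of basic linear algebra.

### 1.1 Our results

We answer this question affirmatively. Throughout, $\widetilde O$ hides polylogarithmic factors in $d,\frac1\alpha,\frac1\epsilon,\frac1\beta,\log R$ and $\log\kappa$.

**Theorem 1** (informal, see Theorem 4). *There is an $\epsilon$-DP algorithm that solves (1) with probability $\ge1-\beta$, using $n=\widetilde O(\frac d{\alpha^2\epsilon}+\frac{d\log R}\epsilon)$ samples. On every input, it runs in time $\widetilde O(nd+d^\omega)$.*

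This runtime is nearly-linear once $n\ge d^{\omega-1}$. The only superlinear operations are matrix products and Cholesky factorizations. Remark 1 gives evidence that some such operation is needed.

For Gaussian data, Theorem 1 is near-optimal when $\epsilon$ is a constant. A second algorithm covers all $\epsilon$.

**Theorem 2** (informal, see Theorem 5). *Suppose in addition that $\mathrm{Cov}(x)=I$ and that $x$ has sub-exponential marginals. Then $n=\widetilde O(\frac d{\alpha^2}+\frac d{\alpha\epsilon}+\frac{d\log R}\epsilon)$ samples suffice. The algorithm always runs in polynomial time. On such data, it runs in time $\widetilde O(nd^{\omega-1})$ with probability $\ge1-\beta$.*

**Theorem 3** (informal, see Theorem 6). *A Gaussian $\mathcal N(\mu,\Sigma)$ with $\|\mu\|\le R$ and $I\preceq\Sigma\preceq\kappa I$ can be learned to total variation distance $\alpha$, under $\epsilon$-DP, from $n=\widetilde O(\frac{d^2}{\alpha^2}+\frac{d^2}{\alpha\epsilon}+\frac{d^2\log\kappa}\epsilon+\frac{d\log R}\epsilon)$ samples. With probability $\ge1-\beta$, the runtime is $\widetilde O(nd^{2\omega-2})$.*

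These sample complexities match [HKMN23] and the packing lower bounds [BKSW19], up to logarithmic factors. The sum-of-squares algorithms keep two advantages: they tolerate adversarial corruptions, and their dependence on $\log\frac1\beta$ is additive. We obtain neither property.

### 1.2 Our techniques

Kumar, Liu, Tian and Yang [KLTY25] sped up the private geometric median. They replace a generic private solver by an explicit update, and expand one step of that update by hand. The resulting stability inequality fails in one regime, which they control separately. We use their inequality in a warm start, and we prove another one-step inequality, for densities, in the boosting phase.

**Warm start.** The observation of [KLTY25] is that a gradient step on $\|\cdot-a\|$ does not separate two points unless both are already near $a$. This bound is deterministic, so it remains usable when $\delta=0$. One pass of SGD on the geometric median objective therefore has worst-case sensitivity twice its step size. This locates $\mu$ to within $O(\sqrt d)$, in linear time.

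**Boosting.** The Gaussian mechanism is not purely private, because adding a point $y$ increases the output density by an unbounded factor far out in the direction $y$. We compensate by letting each point narrow the noise in its own direction. That is, we release a draw from

$$\mathcal N\Big(\sum_i y_i,\ \lambda I-\sum_i y_iy_i^\top\Big). \tag{2}$$

A short expansion (Lemma 4) shows that adding a point now increases the density by at most a constant factor, *everywhere*. The reverse inequality is false, and we repair it by subsampling. If each point is kept with probability $p$, then its presence cannot reduce the density by more than a factor $1-p$. The same argument lets us abort whenever the covariance in (2) is poorly conditioned, since deleting points never causes this.

**Light tails.** Subsampling discards most of the data, which is too wasteful for Theorem 2. There we use an exponential mechanism with a convex potential. When the matrix in (2) is positive definite, the mechanism's density is dominated by a Gaussian with that matrix as its *precision*, up to scaling. On typical data, one round of rejection sampling then gives an exact sample. A general-purpose sampler is called only if this round fails.

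### 1.3 Related work

**Pure private estimation.** Exponential-time estimators with optimal rates appear in [BKSW19, KSU20]. The sum-of-squares approach is developed in [HKM22, HKMN23, AKT+23], and more recently in [CDMM26]. Lowy [Low26] studies pure private convex optimization under moment bounds on gradient norms, which is a different assumption from the directional bound in (1). Fast estimators under approximate DP include [KLSU19, BDKU20, BHS23, KDH23].

**Sources of our tools.** Subsampling, a one-sided density bound and a forced abort are combined in the private parity learner of [KLN+11]. Our Algorithm 2 is a real-valued analog of that learner. Gaussian noise whose covariance *includes* the data's second moment is used under approximate DP in [BBDS12, BHS23, KDH23]. We have not seen the subtracted form (2) used for privacy. Our potential in Section 5 draws on Catoni's truncation [Cat12], on Lipschitz extensions [KNRS13], and on the semidefinite scores of [HKM22]. Geometric localization follows [FKT20, BDKU20], and the reduction from covariances to means follows [KLSU19, CDGW19].

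## 2 Preliminaries

### 2.1 Notation and probability basics

We write $\|\cdot\|$ for the Euclidean and operator norms, $\mathbb B(\nu,r)$ for a Euclidean ball, and $\Pi$ for Euclidean projection. The density of $\mathcal N(m,M)$ is $\varphi(\cdot\,;m,M)$. The letter $C$ denotes a sufficiently large constant. We assume $\alpha,\beta,\epsilon\in(0,1]$ and $R\ge2$.

We count arithmetic operations on real numbers and assume exact draws from standard one-dimensional distributions. We let $\omega>2$ be any constant such that $d\times d$ matrices can be multiplied in time $O(d^\omega)$; one may take $\omega=2.372$ [ADV+25]. Testing positive definiteness, inversion and Cholesky factorization then also take time $O(d^\omega)$ [BH74].

**Fact 1** ([Tro12, Ver18]). *Let $X_i$ be independent random matrices with $\|X_i\|\le b$.*

1. *If the $X_i$ are $d\times d$ and positive semidefinite, and $t\ge2e\|\sum_i\mathbb EX_i\|$, then $\Pr[\|\sum_iX_i\|\ge t]\le d\,2^{-t/b}$.*
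2. *Suppose the $X_i$ are mean-zero, with at most $d$ rows and columns, and let $v$ bound both $\|\sum_i\mathbb EX_iX_i^\top\|$ and $\|\sum_i\mathbb EX_i^\top X_i\|$. For $L\ge\log(2d)$, we have $\|\sum_iX_i\|=O(\sqrt{vL}+bL)$ with probability $\ge1-e^{-L}$.*
3. *If $g\sim\mathcal N(0,I_d)$, then $\|g\|\le\sqrt d+\sqrt{2L}$ with probability $\ge1-e^{-L}$.*

### 2.2 Differential privacy

Two datasets of the same size are *neighboring* if they differ in one entry.

**Definition 1** (Pure DP). An algorithm $\mathcal A$ is *$\epsilon$-DP* if $\Pr[\mathcal A(\mathcal D)\in\mathcal E]\le e^\epsilon\Pr[\mathcal A(\mathcal D')\in\mathcal E]$ for all neighboring $\mathcal D,\mathcal D'$ and all events $\mathcal E$.

Our algorithms split the data into fixed disjoint batches. Each stage reads one batch and the outputs of earlier stages. If every stage is $\epsilon$-DP, then so is the whole algorithm (parallel composition). Transforming individual entries, or averaging fixed disjoint groups of entries, maps neighbors to neighbors.

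**Fact 2** ([HT10]). *Suppose $\|h(\mathcal D)-h(\mathcal D')\|\le\Delta$ for all neighbors, and let $\xi\in\mathbb R^d$ have density $\propto\exp(-\epsilon\|\xi\|/\Delta)$. Then $h(\mathcal D)+\xi$ is $\epsilon$-DP. Moreover, $\|\xi\|\le\frac{2\Delta}\epsilon(d+L)$ with probability $\ge1-e^{-L}$.*

The tail bound follows from Markov's inequality, since $\mathbb E\exp(\frac{\epsilon\|\xi\|}{2\Delta})=2^d$.

### 2.3 Log-concave sampling

We use the following result only as a fallback in Section 5.

**Fact 3** ([AK91, BST14]). *Let $f:[-1,1]^d\to\mathbb R$ be convex and $\Lambda$-Lipschitz, and let $\zeta\in(0,1)$. With $\mathrm{poly}(d,\Lambda,\frac1\zeta)$ time and evaluations of $f$, one can draw a point whose density is everywhere within a factor $e^{\pm\zeta}$ of the density $\propto e^{-f}$.*

This sampler is a Metropolis walk on a grid. It is therefore enough to evaluate a fixed function within $\zeta/C$ of $f$, since such a perturbation changes the stationary probabilities and the conductance by factors $e^{\pm O(\zeta/C)}$.

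## 3 Warm Start via Stable SGD

All of our algorithms maintain a public center $\nu$ and a radius $r$ with $\|\nu-\mu\|\le r$, and repeatedly shrink $r$. In this section, we halve $r$ when $r\ge4\sqrt d$. For a step size $\eta>0$, define

$$G_a(z):=z-\eta\,\frac{z-a}{\|z-a\|},\qquad G_a(a):=a.$$

> **Algorithm 1:** $\mathsf{StableSGD}(\{x_t\}_{t\in[T]},\nu,r,\epsilon)$
> 1. $\eta\gets4r/T$ and $z_1\gets\nu$.
> 2. For $t\in[T]$: $z_{t+1}\gets\Pi_{\mathbb B(\nu,r)}(G_{x_t}(z_t))$.
> 3. Return $\frac1T\sum_{t\in[T]}z_t+\xi$, where $\xi$ has density $\propto\exp(-\frac{\epsilon\|\xi\|}{2\eta})$.

The next lemma and its proof are due to [KLTY25], who state it with the constant $3$.

**Lemma 1.** *For all $a,z,z'$, we have $\|G_a(z)-G_a(z')\|\le\max(\|z-z'\|,2\eta)$.*

*Proof.* Write $z=a+su$ and $z'=a+s'u'$, with $u,u'$ unit vectors and $s,s'\ge0$. If $s=0$, the left side is at most $\max(s',\eta)$, and the case $s'=0$ is symmetric. Otherwise,

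$$\|z-z'\|^2-\|G_a(z)-G_a(z')\|^2=2\eta\,(s+s'-\eta)(1-\langle u,u'\rangle).$$

This is nonnegative if $s+s'\ge\eta$. If $s+s'<\eta$, both images lie in $\mathbb B(a,\eta)$. ∎

**Lemma 2.** *Algorithm 1 is $\epsilon$-DP, and runs in time $O(Td)$.*

*Proof.* Two runs on neighboring inputs agree until the differing entry is read. After that step, they are within $2\eta$ of each other. By Lemma 1 and the nonexpansiveness of projections, they remain within $2\eta$. The same holds for their average iterates, so Fact 2 applies. Each step takes time $O(d)$. ∎

**Lemma 3.** *Assume (1), $\|\nu-\mu\|\le r$, $r\ge4\sqrt d$, and $T\ge C(d+L)/\epsilon$. With probability $\ge1-2e^{-L}$, Algorithm 1 returns a point within $r/2$ of $\mu$.*

*Proof.* Let $g_t:=(z_t-G_{x_t}(z_t))/\eta$, which is a subgradient of $\|\cdot-x_t\|$ at $z_t$. Let $Y_t:=\langle g_t,z_t-\mu\rangle\in[-2r,2r]$. The regret bound for projected gradient descent gives $\sum_tY_t\le\frac{r^2}{2\eta}+\frac{\eta T}2$.

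By convexity, $Y_t\ge\|z_t-x_t\|-\|\mu-x_t\|$. Jensen's inequality and (1) then give

$$\mathbb E[Y_t\mid x_1,\dots,x_{t-1}]\ge\|z_t-\mu\|-\sqrt d.$$

Applying the Azuma–Hoeffding inequality and Fact 2, with probability $\ge1-2e^{-L}$ the error is at most

$$\frac1T\sum_t\|z_t-\mu\|+\|\xi\|\le\sqrt d+\frac r8+\frac{2r}T+r\sqrt{\frac{8L}T}+\frac{16r(d+L)}{T\epsilon}\le\sqrt d+\frac r4\le\frac r2.\qquad∎$$

## 4 Boosting via Subtracted Covariances

In this section, we halve $r$ at any scale and prove our main result. Given $y_1,\dots,y_N\in\mathbb R^d$, $\lambda>0$ and $S\subseteq[N]$, let

$$m_S:=\sum_{i\in S}y_i,\qquad M_S:=\lambda I-\sum_{i\in S}y_iy_i^\top.$$

With $p:=\epsilon/4$, we call $S$ *admissible* if $|S|<6pN$ and $M_S\succ\frac\lambda2I$. Every subset of an admissible set is admissible.

> **Algorithm 2:** $\mathsf{PureGaussian}(\{y_i\}_{i\in[N]},\lambda,\epsilon)$
> 1. With probability $\frac12$, return $\bot$.
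> 2. Put each $i\in[N]$ in $S$ independently with probability $p=\epsilon/4$.
> 3. If $S$ is not admissible, return $\bot$.
> 4. Return $\frac1{pN}\theta$, for $\theta\sim\mathcal N(m_S,M_S)$.

Checking $|S|$ before forming $M_S$, the algorithm runs in time $O(N+(pN+d)d^{\omega-1})$.

### 4.1 Privacy of Algorithm 2

We first prove the one-step inequality behind the algorithm.

**Lemma 4.** *For all $M\succ0$ and $m,y,\theta\in\mathbb R^d$,*

$$\varphi(\theta;m+y,M)\le\sqrt{e\,(1+y^\top M^{-1}y)}\cdot\varphi(\theta;m,M+yy^\top).$$

*Proof.* Let $\xi:=\theta-m-y$. For every $h\in\mathbb R^d$,

$$2\langle h,\xi+y\rangle-h^\top(M+yy^\top)h=\big(2\langle h,\xi\rangle-h^\top Mh\big)+\big(2\langle h,y\rangle-\langle h,y\rangle^2\big)\le\xi^\top M^{-1}\xi+1.$$

Maximizing over $h$ shows that

$$(\theta-m)^\top(M+yy^\top)^{-1}(\theta-m)\le\xi^\top M^{-1}\xi+1.$$

The exponential factors of the two densities thus have ratio at most $\sqrt e$. The normalizing constants contribute the remaining factor, because $\det(M+yy^\top)=(1+y^\top M^{-1}y)\det M$. ∎

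**Lemma 5.** *Algorithm 2 is $\epsilon$-DP.*

*Proof.* Fix neighboring inputs that differ in entry $j$. Define $f_S:=\frac12\varphi(\cdot\,;m_S,M_S)$ if $S$ is admissible, and $f_S:=0$ otherwise. We claim that

$$f_{S\cup\{j\}}\le\tfrac73f_S\quad\text{pointwise, for all }S\not\ni j. \tag{3}$$

This is trivial unless $S\cup\{j\}$ is admissible. In that case $S$ is admissible as well. Moreover, $M_{S\cup\{j\}}\succ\frac\lambda2I$ forces $\|y_j\|^2<\frac\lambda2$, so $y_j^\top M_{S\cup\{j\}}^{-1}y_j\le1$. Lemma 4 then gives (3), as $\sqrt{2e}<\frac73$.

Let $q_0:=\mathbb Ef_S$ and $q_1:=\mathbb Ef_{S\cup\{j\}}$, where $S$ is the random subsample of $[N]\setminus\{j\}$. On outcomes other than $\bot$, the density of $\theta$ is $(1-p)q_0+pq_1$. By (3), this lies between $(1-p)q_0$ and $(1-p+\frac73p)q_0$. Since $q_0$ does not depend on $y_j$, the densities for the two inputs have ratio at most

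$$1+\frac{7p}{3(1-p)}\le1+\frac79\epsilon\le e^\epsilon.$$

Finally, the probability of $\bot$ is at least $\frac12$ on either input. Changing $y_j$ alters it by at most $\frac p2$, so this outcome has ratio at most $1+p\le e^\epsilon$. ∎

### 4.2 Utility of Algorithm 2

**Lemma 6.** *Let $y_1,\dots,y_N$ be i.i.d., with $\|y_i\|\le16r\sqrt d$ and $\mathbb Ey_iy_i^\top\preceq2r^2I$. Let $L\ge\log(2d)$, $k:=pN\ge CdL$, and $\lambda=24kr^2$. Conditioned on passing Line 1, Algorithm 2 returns a point within $r/4$ of $\mathbb Ey_1$ with probability $\ge1-4e^{-L}$.*

*Proof.* The vectors $\mathbb 1_{i\in S}\,y_i$ are i.i.d. Each of the following four statements fails with probability at most $e^{-L}$.

- We have $|S|<6k$, by Fact 1(1) in dimension one.
- We have $\|\sum_{i\in S}y_iy_i^\top\|<12kr^2=\lambda/2$. This is Fact 1(1) with $b=256dr^2$, since the expected sum has norm at most $2kr^2$.
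- We have $\|m_S-k\,\mathbb Ey_1\|=O(r\sqrt{kdL}+r\sqrt dL)\le kr/8$. This is Fact 1(2) with $v=2kdr^2$.
- If $S$ is admissible, then $\|\theta-m_S\|\le\sqrt\lambda(\sqrt d+\sqrt{2L})\le kr/8$, by Fact 1(3).

The first two statements make $S$ admissible, and the last two bound the error. ∎

Combining Lemma 6 with the warm start gives our main theorem.

**Theorem 4.** *Let $J:=\lceil\log_2\frac R\alpha\rceil$ and $L:=\log\frac{10dJ}\beta$. There is an $\epsilon$-DP algorithm that uses*

$$n=O\left(\frac{dL^2}\epsilon\Big(\frac1{\alpha^2}+\log(2d)\Big)+\frac{(d+L)\log R}\epsilon\right)$$

*samples and, under (1), returns $\hat\mu$ with $\|\hat\mu-\mu\|\le\alpha$ with probability $\ge1-\beta$. On every input, it runs in time $O(nd+d^\omega L^2\log\frac{2d}\alpha)$.*

*Proof.* Start from $\nu=0$, and run $J$ phases with radii $r=R,\frac R2,\frac R4,\dots$. If $r\ge4\sqrt d$, replace $\nu$ by the output of Algorithm 1 on a fresh batch of $\lceil C(d+L)/\epsilon\rceil$ samples.

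If $r<4\sqrt d$, run $\lceil2L\rceil$ trials on fresh batches. Each trial forms $N=\lceil4CdL/\epsilon\rceil$ averages $\bar x_i$, each of $\lceil r^{-2}\rceil$ samples. It sets

$$z_i:=\bar x_i-\nu,\qquad y_i:=z_i\,\mathbb 1_{\|z_i\|\le16r\sqrt d},$$

and calls Algorithm 2 with the $\lambda$ of Lemma 6. We add the first output other than $\bot$ to $\nu$, if there is one. Privacy follows from Lemmas 2 and 5 and parallel composition.

For utility, suppose $\|\nu-\mu\|\le r$ at the start of a phase. We show that the phase ends with $\|\nu-\mu\|\le r/2$, except with probability $5e^{-L}$. For $r\ge4\sqrt d$, this is Lemma 3.

Otherwise, $\mathbb Ez_i=\mu-\nu$ and $\mathbb Ez_iz_i^\top\preceq2r^2I$. By Markov's inequality, $y_i\ne z_i$ with probability at most $\frac1{128}$. Applying Cauchy–Schwarz in each direction,

$$\|\mathbb Ey_i-(\mu-\nu)\|\le\sqrt{2r^2/128}=r/8.$$

Some trial passes Line 1, except with probability $e^{-L}$. By Lemma 6, the first such trial returns a point within $\frac r4+\frac r8$ of $\mu-\nu$, except with probability $4e^{-L}$. A union bound over the $J$ phases proves the error guarantee.

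There are $O(\log R)$ phases of the first kind. There are $O(\log\frac{2d}\alpha)$ phases of the second kind, over which $\lceil r^{-2}\rceil$ sums to $O(\alpha^{-2}+\log(2d))$. Each trial spends time $O(Ld^\omega)$ beyond reading its batch. This gives both complexity bounds. ∎

**Remark 1.** Any pure private estimator must solve a detection problem with exponentially small error. Let $\mathcal A$ be $\epsilon$-DP, with error at most $1$ with probability $\frac23$ on $\mathcal N(\mu,I)$ whenever $\|\mu\|\le15$. Consider the test that shifts its input by a uniform $\mu\in\mathbb B(0,15)$, runs $\mathcal A$, and accepts if the output is within $1$ of $\mu$. This test accepts samples from $\mathcal N(0,I)$ with probability $\ge\frac23$.

Now draw $u$ uniformly from $\mathbb B(0,15)$. Let the input consist of samples from $\mathcal N(-u,I)$, followed by $\lfloor d/\epsilon\rfloor$ arbitrary points. These last points can cancel the shift in the mean, leaving a spike in the covariance. Replacing them by zeros after the shift changes the acceptance probability by a factor of at most $e^d$. The resulting dataset depends on $(\mu,u)$ only through $\mu-u\in\mathbb B(0,30)$, so it is accepted with probability at most $(30/15^2)^d$. Hence the original input is accepted with probability at most $(2e/15)^d\le e^{-d}$.

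We know of no nearly-linear time test with this guarantee. This is evidence that the $d^\omega$ term is natural, but it is not a lower bound.

## 5 Sharper Rates for Light-Tailed Data

In this section, we prove Theorems 2 and 3. Fix a constant $C_0$, on which other constants may depend. We call a random vector $z$ *light-tailed* if

$$\Pr[|\langle u,z-\mathbb Ez\rangle|>t]\le2e^{-t/C_0}\quad\text{for all unit vectors }u\text{ and all }t>0.$$

Let $q(t):=t+t^2/2$, and note that $q\ge-\frac12$. Given $y_1,\dots,y_n$ and parameters $\lambda,B>0$, define

$$W:=\Big\{w\in[0,1]^n:\sum_iw_iy_iy_i^\top\preceq\lambda I\Big\},$$

$$H(v):=\frac\lambda2\|v\|^2-\min_{w\in W}\sum_{i\in[n]}\Big(w_i\,q(\langle y_i,v\rangle)+(1-w_i)B\Big). \tag{4}$$

Let $\pi$ be the density $\propto e^{-\tau H}$ on $[-1,1]^d$. Our algorithm samples from $\pi$, with the parameters below. The constant $C_1$ is chosen in Lemma 9.

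> **Algorithm 3:** $\mathsf{PureTilt}(\{y_i\}_{i\in[n]},r,\epsilon,\beta)$, for $r\in(0,1]$
> 1. $L\gets\log\frac{20nd}\beta$, $\;\gamma\gets105r$, $\;\lambda\gets(1+\gamma)n$, $\;B\gets C_1L^2$, $\;\tau\gets\frac\epsilon{4B+2}$.
> 2. Replace each $y_i$ satisfying $\|y_i\|^2>\lambda$ by $0$.
> 3. $m\gets\sum_iy_i$ and $M\gets\lambda I-\sum_iy_iy_i^\top$.
> 4. If $M\succ0$, draw $v\sim\mathcal N(M^{-1}m,\frac1\tau M^{-1})$, and return $\gamma v$ with probability
> $$\mathbb 1_{v\in[-1,1]^d}\cdot\exp\Big(-\tau\sum_i\big(q(\langle y_i,v\rangle)-B\big)_+\Big).$$
> 5. If nothing was returned, draw $v$ using Fact 3 with $f=\tau H$ and $\zeta=\epsilon/4$, and return $\gamma v$.

### 5.1 Privacy of Algorithm 3

**Lemma 7.** *Line 5 can be implemented in time $\mathrm{poly}(n,d,\frac1\epsilon,L)$.*

*Proof.* Let $M_w:=\lambda I-\sum_iw_iy_iy_i^\top$. Then $H$ is the maximum over $w\in W$ of

$$\tfrac12v^\top M_wv-\Big\langle\sum_iw_iy_i,\,v\Big\rangle-B\sum_i(1-w_i).$$

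Each of these functions is convex, as $M_w\succeq0$. Cauchy–Schwarz gives $\|\sum_iw_iy_i\|\le\sqrt{n\lambda}$, so each is $(\lambda\sqrt d+\sqrt{n\lambda})$-Lipschitz on the cube. Both properties pass to $H$.

Evaluating $H$ means optimizing a linear function with polynomially bounded coefficients over $W$. By Line 2, $[0,\frac1n]^n\subseteq W\subseteq[0,1]^n$. The ellipsoid method therefore evaluates $H$ to inverse-polynomial accuracy, deterministically and in polynomial time [GLS88]. The claim follows from Fact 3. ∎

**Lemma 8.** *Algorithm 3 is $\epsilon$-DP.*

*Proof.* Fix neighbors that differ in entry $j$. Let $H_0$ be defined as in (4), with the added constraint $w_j=0$, so that $H_0$ does not depend on $y_j$. Setting $w_j$ to zero preserves membership in $W$. It raises the sum in (4) by $w_j(B-q(\langle y_j,v\rangle))\le B+\frac12$. Hence

$$H_0\le H\le H_0+B+\tfrac12$$

on both inputs. Their densities $\pi$ are thus within a factor $e^{\tau(2B+1)}=e^{\epsilon/2}$ of each other.

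If $M\succ0$, then $W=[0,1]^n$, and minimizing in each $w_i$ separately gives

$$H(v)=\tfrac12v^\top Mv-\langle m,v\rangle+\sum_i\big(q(\langle y_i,v\rangle)-B\big)_+.$$

Line 4 is therefore exact rejection sampling: conditioned on acceptance, $v\sim\pi$. On any input, the final law of $v$ is a mixture of $\pi$ and a density within $e^{\pm\epsilon/4}$ of $\pi$. Whatever the mixing weight, this law is within $e^{\pm\epsilon/4}$ of $\pi$. The total privacy loss is at most $\frac\epsilon4+\frac\epsilon2+\frac\epsilon4$. ∎

### 5.2 Utility of Algorithm 3

**Lemma 9.** *Let the inputs be i.i.d. copies of a light-tailed $z$ with mean $\Delta$, where $\|\Delta\|\le r\le1$ and $\|\mathrm{Cov}(z)-I\|\le3r$. Suppose that*

$$n\ge C\Big(\frac{dL^3}{r^2}+\frac{dL^4}{r\epsilon}\Big).$$

*With probability $\ge1-\beta$, Algorithm 3 returns on Line 4, in time $O(nd^{\omega-1})$, a point within $r/8$ of $\Delta$.*

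*Proof.* Write the inputs as $z_i$, and let $\rho:=1+C_0\sqrt dL$. We use six events, each of which fails with probability at most $\beta/10$. The first three are

$$\max_i\|z_i\|\le\rho,\qquad\Big\|\frac1n\sum_iz_i-\Delta\Big\|\le\frac r{40},\qquad\Big\|\frac1n\sum_iz_iz_i^\top-I\Big\|\le5r. \tag{5}$$

The first is a union bound over all $nd$ coordinates. The second is the scalar Bernstein inequality for sub-exponential variables [Ver18], applied in each coordinate.

For the third, note that $\|\mathbb Ezz^\top-I\|\le4r$. Truncating $z$ at norm $\rho$ changes its second moment by $O(\Pr[\|z\|>\rho]^{1/2})=O(n^{-1/2})\le r/2$, by Cauchy–Schwarz. For the truncated vectors, Fact 1(2) bounds the empirical deviation by $O(\rho\sqrt{L/n}+\rho^2L/n)\le r/2$. Under the first event, truncation changes no sample.

Assume (5). Since $\rho^2\le n\le\lambda$, Line 2 changes nothing. Also,

$$100rn\,I\preceq M\preceq110rn\,I,\qquad\text{so}\qquad\|\gamma nM^{-1}-I\|\le\tfrac1{20}.$$

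Write $v=M^{-1}m+(\tau M)^{-1/2}g$, with $g\sim\mathcal N(0,I)$. The fourth event is $\|g\|\le\sqrt d+\sqrt{2L}$. Our assumption on $n$ makes $nr\tau$ at least a large multiple of $dL^2$, and so

$$\|\gamma v-\Delta\|\le\frac1{20}\cdot\frac{41r}{40}+\frac r{40}+\frac{105r(\sqrt d+\sqrt{2L})}{\sqrt{100\,rn\tau}}\le\frac r8.$$

In particular, $\|v\|\le1$.

It remains to show that $q(\langle z_i,v\rangle)\le B$ for all $i$, so that Line 4 accepts with probability one. Let

$$s_i:=z_i^\top M^{-1}z_i\le\frac{\rho^2}{100rn}\le\tau\le1.$$

Given the data, $\langle z_i,(\tau M)^{-1/2}g\rangle$ is a centered Gaussian with variance $s_i/\tau\le1$. The fifth event is that all of these have magnitude at most $\sqrt{2L}$.

For the remaining term, we leave out one sample. Define

$$a_i:=\Big(\lambda I-\sum_{j\ne i}z_jz_j^\top\Big)^{-1}\sum_{j\ne i}z_j,$$

with $a_i:=0$ if the matrix is singular. This vector is independent of $z_i$. The sixth event is that $|\langle z_i,a_i\rangle|\le1+C_0L$ for every $i$ with $\|a_i\|\le1$. Under (5), we have $\|a_i\|\le\frac{\|m\|+\rho}{100rn}\le1$ for all $i$. By the Sherman–Morrison formula,

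$$\langle z_i,M^{-1}m\rangle=(1+s_i)\langle z_i,a_i\rangle+s_i.$$

Therefore $|\langle z_i,v\rangle|\le3+2C_0L+\sqrt{2L}$ for all $i$. Choosing $C_1$ large in terms of $C_0$, and then $C$ large in terms of $C_1$, gives $q(\langle z_i,v\rangle)\le B$. Lines 1 to 4 are dominated by the cost of forming $M$. ∎

**Theorem 5.** *Let $x$ be light-tailed with mean $\mu$, where $\|\mu\|\le R$ and $\|\mathrm{Cov}(x)-I\|\le\alpha$. Let $L:=\log\frac{2d\log(2R)}{\alpha\epsilon\beta}$. There is a polynomial-time $\epsilon$-DP algorithm that uses*

$$n=O\left(\frac{dL^3}{\alpha^2}+\frac{dL^4}{\alpha\epsilon}+\frac{(d+L)\log R}\epsilon\right)$$

*samples. With probability $\ge1-\beta$, it runs in time $\widetilde O(nd^{\omega-1})$ and returns $\hat\mu$ with $\|\hat\mu-\mu\|\le\alpha$.*

*Proof.* Applying Theorem 4 to $x/2$ gives $\nu$ with $\|\nu-\mu\|\le1$. For $r=1,\frac18,\frac1{64},\dots$, as long as $r>\alpha$, run Algorithm 3 on fresh samples of $x-\nu$ and add its output to $\nu$. Split $\beta$ evenly among these calls and the first one. By Lemma 9, each call reduces the error bound from $r$ to $r/8$. The batch sizes are bounded by a geometric series. Privacy and the worst-case runtime follow from Lemmas 7 and 8. ∎

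### 5.3 Learning Gaussians

**Theorem 6.** *Suppose $\|\mu\|\le R$, $I\preceq\Sigma\preceq\kappa I$, and $\alpha\le\frac12$. There is a polynomial-time $\epsilon$-DP algorithm that uses*

$$n=\widetilde O\left(\frac{d^2}{\alpha^2}+\frac{d^2}{\alpha\epsilon}+\frac{d^2\log\kappa}\epsilon+\frac{d\log R}\epsilon\right)$$

*samples from $\mathcal N(\mu,\Sigma)$. With probability $\ge1-\beta$, it runs in time $\widetilde O(nd^{2\omega-2})$ and returns a Gaussian within total variation distance $O(\alpha)$ of $\mathcal N(\mu,\Sigma)$.*

*Proof.* Scaled differences of pairs of samples give draws $\tilde x\sim\mathcal N(0,\Sigma)$. We maintain a public matrix $P=FF^\top\succ0$, where $F$ is its Cholesky factor, and we skip any update that would violate $P\succ0$. Let

$$Q:=F^{-1}\Sigma F^{-\top},\qquad Z:=\tfrac1{\sqrt2}\big(F^{-1}\tilde x\tilde x^\top F^{-\top}-I\big).$$

View $Z$ as a vector in the space of symmetric matrices, which has dimension $d(d+1)/2$ and carries the Frobenius norm. Its mean is $(Q-I)/\sqrt2$, and its covariance operator is $U\mapsto QUQ$. If $\|Q\|\le2$, then $Z$ is light-tailed for a universal $C_0$. Indeed, each centered marginal has the form $\sum_ac_a(g_a^2-1)$, for independent standard Gaussians $g_a$ and $\|c\|\le2$.

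We use one observation repeatedly. If $\hat Q\succ0$ and we set $P\gets F\hat QF^\top$, then the new matrix $Q^+$ has the same eigenvalues as $\hat Q^{-1/2}Q\hat Q^{-1/2}$. Hence

$$\|Q^+-I\|_F\le\frac{\|\hat Q-Q\|_F}{\lambda_{\min}(\hat Q)}. \tag{6}$$

*Coarse rounds.* Start from $P=\kappa I$. Whenever $P\succeq\Sigma$, we have $\mathrm{Cov}(Z)\preceq I$ and $\|\mathbb EZ\|_F\le\sqrt d$. Theorem 4 then yields $\hat Q$ with $\|\hat Q-Q\|_F\le\frac1{10}$, from $\widetilde O(d^2/\epsilon)$ samples. The update $P^+:=F(\hat Q+\frac1{10}I)F^\top$ satisfies

$$\Sigma\preceq P^+\preceq\Sigma+\tfrac15P.$$

After $j$ rounds, $\Sigma\preceq P\preceq\frac54\Sigma+5^{-j}\kappa I$. So $\lceil\log_5\kappa\rceil$ rounds give $\frac13I\preceq Q\preceq I$. We make one more call and set $P\gets F\hat QF^\top$. By (6), now $\|Q-I\|_F\le\frac12$.

*Fine rounds.* Suppose $\|Q-I\|_F\le r\le\frac12$. Then $\|\mathbb EZ\|_F\le r$ and $\|\mathrm{Cov}(Z)-I\|\le(1+r)^2-1\le3r$. Lemma 9 yields $\hat Q$ with $\|\hat Q-Q\|_F\le0.18r$, and hence $\lambda_{\min}(\hat Q)\ge0.41$. By (6), the update $P\gets F\hat QF^\top$ halves $r$. We stop once $r\le\alpha$, having used $\widetilde O(\frac{d^2}{\alpha^2}+\frac{d^2}{\alpha\epsilon})$ samples in these rounds.

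*The mean.* For $x\sim\mathcal N(\mu,\Sigma)$, the vector $F^{-1}x$ has covariance $Q$, and its mean has norm at most $\sqrt2R$. Theorem 5 gives $\hat\mu$ with $\|F^{-1}(\hat\mu-\mu)\|\le\alpha$. The KL divergence from $\mathcal N(\mu,\Sigma)$ to $\mathcal N(\hat\mu,P)$ is then $O(\alpha^2)$, and Pinsker's inequality gives the accuracy claim.

All calls use disjoint batches, so the algorithm is $\epsilon$-DP. Splitting $\beta$ evenly among them costs only logarithmic factors. The runtime follows from Theorems 4 and 5 and Lemma 9, applied in dimension $O(d^2)$. ∎
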